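\documentclass[a4paper,english]{amsart}

\usepackage{amsfonts,amsmath,amssymb}
\usepackage{enumerate}

\title[Sobolev inequalities above the rank]{Sobolev Inequalities above the Rank and Property A in Non Positive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Mass}{\mathbf{M}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\begin{abstract}
On a Cartan--Hadamard manifold with bounded curvature, we prove the Sobolev inequality for differential forms in every degree above the rank and for all large exponents. We also prove Gromov's conjecture that a proper cocompact CAT(0) space satisfies a linear isoperimetric inequality for cycles whose dimension is at least the rank. \\
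Both results rest on a third one: every CAT(0) space of bounded geometry has Yu's property A. In particular, all CAT(0) groups are exact.
\end{abstract}

\maketitle

\section{Introduction}

Our first result is a Sobolev inequality for differential forms in non positive curvature.

\begin{thm}\label{th.sob}
Let $(M,g)$ be the universal cover of a closed Riemannian manifold of non positive sectional curvature, and let $\nu$ be the largest dimension of a flat in $M$. There is a number $p_0<\infty$ with the following property. If $k>\nu$ and $p_0\leq p\leq q\leq\infty$, then every closed $k$-form $\omega\in L^p$ has a primitive $\theta$ such that
\begin{equation}\label{ineq.sob}
 \|\theta\|_{L^q(M)}\leq C\,\|\omega\|_{L^p(M)},
\end{equation}
where $C$ does not depend on $\omega$. For $p=q=\infty$ and $k\geq1$, this inequality holds if and only if $k>\nu$.
\end{thm}

Gol'dshtein and Troyanov \cite[Theorem 6.1]{GT} showed that (\ref{ineq.sob}) is equivalent to the vanishing of the $L_{q,p}$-cohomology $H^k_{q,p}(M)$, and they raised the problem of finding the geometric conditions under which it holds on a non compact manifold. Vanishing for large $p$ was known in pinched negative curvature \cite{Pansu,GT2} and for symmetric spaces \cite{BR}. In both cases one has explicit control of the Jacobi fields. Theorem \ref{th.sob} assumes only the absence of flats. The group action is not essential either, see Theorem \ref{th.sobgen}.

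\medskip

The case $p=q=\infty$ is dual to a linear isoperimetric inequality for real cycles. We prove this inequality for integral cycles and for singular spaces.

\begin{thm}\label{th.iso}
Let $X$ be a complete CAT(0) space of bounded geometry, and let $k\geq\max(\rk X,1)$. There is a constant $C$ such that every compactly supported integral $k$-cycle $z$ in $X$ is the boundary of an integral current $V$ with
$$ \Mass(V)\leq C\,\Mass(z).$$
This applies in particular if $X$ is proper, cocompact and contains no $(k+1)$-flat.
\end{thm}

Bounded geometry and the rank $\rk X$ are defined in section \ref{sec.def}, and $\Mass$ is the mass in the sense of \cite{AK}.

The cocompact case was conjectured by Gromov \cite[\S 6.B$_2$]{Gromov}. Wenger \cite{Wenger} obtained the bound $o(\Mass(z)^{1+1/k})$. A linear bound was known for hyperbolic groups \cite{Lang}, for symmetric spaces \cite{Leuz}, for homogeneous Hadamard manifolds \cite{Isl}, and for cycles with controlled density \cite{GL}. In asymptotic rank two, Lang, Stadler and Urech \cite{LSU} reached every exponent larger than $1$ under additional hypotheses.

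\medskip

To prove these theorems we have to cut an arbitrary chain into bounded pieces at a small cost. The possibility of doing so is Yu's property A \cite{Yu}, and it is the main new ingredient.

\begin{thm}\label{th.A}
Every metric space of bounded geometry with a convex geodesic bicombing has property A. In particular, this holds for CAT(0) spaces of bounded geometry.
\end{thm}

\begin{cor}\label{cor.exact}
Every CAT(0) group and every Helly group has property A. Such a group therefore embeds coarsely in a Hilbert space, and its reduced $C^*$-algebra is exact.
\end{cor}

Whether CAT(0) groups have property A is a long standing question. It had been answered for finite dimensional cube complexes \cite{BCGNW}, for buildings \cite{Lec}, for linear groups \cite{GHW} and for coarse median spaces of finite rank \cite{SW}. To our knowledge it was open even for fundamental groups of closed non positively curved manifolds. Bounded geometry cannot be dropped, since some CAT(0) spaces contain expanders \cite{Kondo}. We do not decide whether CAT(0) groups have finite asymptotic dimension.

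\bigskip

{\footnotesize
\begin{enumerate}
\item[\textbf{Content}]
\item[1.] Introduction
\item[2.] Definitions
\item[3.] Counting geodesics which end at a given point
\item[4.] Property A
\item[5.] Chains and fillings
\item[6.] Almost splitting
\item[7.] Contraction of chains above the rank
\item[8.] The linear isoperimetric inequality
\item[9.] $L_{q,p}$-cohomology and the Sobolev inequality
\end{enumerate}
}

\medskip

The argument runs as follows. In section 3 we watch geodesics merge on their way to a point $o$. By convexity and bounded geometry, only boundedly many essentially different merging speeds can occur near a given geodesic at a given time. This forces subexponential growth at most scales. In section 4 we use it to replace a base point at distance $2^j$ by a random base point at distance $2^{j-1}$. The costs of these steps are not summable, but their squares are, and this suffices for property A. In sections 5 to 7 we combine property A with an induction on the rank to construct chain maps of small norm. Sections 8 and 9 deduce Theorems \ref{th.iso} and \ref{th.sob}.

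\medskip

\textbf{Remark.} Several tools are borrowed. The passage from subexponential growth to almost invariant measures is a variant of the criterion used in \cite{SW}, which goes back to Kaimanovich and Ozawa. Adding squared Hellinger distances is the idea behind Kakutani's theorem on product measures. The induction on the rank through transverse spaces is modelled on the study of amenable isometry groups in \cite{AB,Cap}.

\section{Definitions}\label{sec.def}

A subset of a metric space $X$ is \emph{separated} if its points are at mutual distances $>1$. A \emph{net} is a maximal separated subset, so every point is within distance $1$ of a net. We write $B(x,r)$ for the closed ball.

\begin{defn}
The space $X$ has \emph{bounded geometry}, with packing function $N\geq1$, if every separated subset of an open ball of radius $r$ has at most $N(r)$ elements.
\end{defn}

This holds for proper cocompact spaces. By volume comparison it also holds for complete Riemannian manifolds with curvature bounded below.

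\medskip

A \emph{convex geodesic bicombing} is a choice, for all $x,y\in X$, of a constant speed geodesic $\gamma_{xy}:[0,1]\to X$ from $x$ to $y$, such that all the functions $t\mapsto d(\gamma_{xy}(t),\gamma_{x'y'}(t))$ are convex. The geodesics of a CAT(0) space form such a bicombing. We refer to \cite{BH} for CAT(0) geometry.

\begin{defn}
A space of bounded geometry has \emph{property A} if a net $Z$ satisfies the following condition. For all $a,\varepsilon>0$ there are $S<\infty$ and probability measures $(\mu_x)_{x\in Z}$ on $Z$, with $\mu_x$ supported in $B(x,S)$ and $\|\mu_x-\mu_{x'}\|_{\ell^1}\leq\varepsilon$ whenever $d(x,x')\leq a$.
\end{defn}

This is the form given to Yu's definition in \cite{HR}. It is a coarse invariant.

\begin{defn}
A \emph{rough $j$-cube} of size $L\geq1$ in $X$ is a map $u$ from $\{0,1,\dots,L\}^j\subset\R^j$ to $X$ such that $\big|\,d(u(v),u(w))-|v-w|\,\big|<1$ for all $v,w$. The \emph{rank} $\rk X$ is the supremum of all $j$ such that $X$ contains rough $j$-cubes of every size.
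\end{defn}

Bounded geometry implies that the rank is finite. Rough cubes of growing size give a Euclidean cube in an asymptotic cone, so $\rk X$ is at most the asymptotic rank of \cite{Wenger}. If $X$ is CAT(0), proper and cocompact, they give a quasi-flat in $X$, hence a flat of the same dimension by \cite[Theorem C]{Kleiner}. In that case $\rk X$ is the largest dimension of a flat.

\medskip

We denote by $\HH(N,\nu,L)$ the class of non empty complete CAT(0) spaces with packing function $N$ which contain no rough $(\nu+1)$-cube of size $L$. It has three elementary properties.

\begin{enumerate}[a.)]
\item It is closed under pointed ultralimits. Indeed, a violation of the packing condition or of the cube condition consists of finitely many strict inequalities.
\item If $\nu\geq1$, $Y$ is a complete CAT(0) space and $\R\times Y$ embeds isometrically in a member of $\HH(N,\nu,L)$, then $Y\in\HH(N,\nu-1,L)$. Indeed, the product of a rough cube with $\{0,\dots,L\}$ is a rough cube.
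\item The members of $\HH(N,0,L)$ have diameter at most $L$.
\end{enumerate}

\section{Counting geodesics which end at a given point}\label{sec.count}

In this section and the next, $X$ is a space of bounded geometry with a convex geodesic bicombing, and $Q=N(7)$. Fix a point $o\in X$ and a finite set $F\subset X$. For $y,y'\in F$ put $\gamma_y=\gamma_{yo}$ and
$$ d_t(y,y')=d(\gamma_y(t),\gamma_{y'}(t))\quad (0\leq t\leq1),\qquad d_t(y,y')=0\quad(t\geq1).$$
Each $d_t$ is a pseudo-distance on $F$, and $d_0=d$. We use the following facts.

\begin{enumerate}[(D1)]
\item The function $t\mapsto d_t(y,y')$ is convex and non increasing on $[0,\infty)$.
\item If $d(y,y')\leq R$, $t\geq\frac14$ and $s\geq0$, then $d_t(y,y')-d_{t+s}(y,y')\leq4Rs$.
\item A $d_t$-separated subset of a $d_t$-ball of radius $6$ has at most $Q$ elements.
\end{enumerate}

Property (D1) holds because a non negative convex function on $[0,1]$ which vanishes at $1$ is non increasing. For (D2), the slope on $[t,t+s]$ is at least the slope on $[0,\frac14]$, which is at least $-4R$. Property (D3) is the packing condition.

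\medskip

Let $m\geq2$ be an integer. The numbers
$$ R=(8m)^i,\qquad 1\leq i\leq 2Qm,$$
will be called the \emph{scales}.

\begin{defn}
Let $R$ be a scale and $y\in F$. A time $t\in[\frac14,1]$ is \emph{$R$-active} for $y$ if there is a point $y'\in F$, called a witness, such that
$$ d(y,y')\leq R,\qquad 3\leq d_t(y,y')\leq4,\qquad d_{t+m/R}(y,y')\leq1.$$
We denote by $G_R$ the set of all $y\in F$ whose $R$-active times form a set of Lebesgue measure at most $1/m$.
\end{defn}

\begin{lem}\label{lem.scales}
Every $y\in F$ belongs to $G_R$ for at least $Qm$ scales $R$.
\end{lem}

\textbf{Proof} Suppose that $t$ is active for $y$ at two scales $R_1>R_2$, with witnesses $y_1$ and $y_2$. Put $t'=t+m/R_1$. Then $d_{t'}(y,y_1)\leq1$. Since $R_1\geq8mR_2$, property (D2) gives
$$ d_{t'}(y,y_2)\geq 3-4R_2\,\frac{m}{R_1}\geq\frac52 .$$
By (D1) we get $d_t(y_1,y_2)\geq d_{t'}(y_1,y_2)\geq\frac32$. So the witnesses for different scales are $d_t$-separated, and they lie within $d_t$-distance $4$ of $y$.

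By (D3), a given time is therefore active for $y$ at no more than $Q$ scales. Integrating in $t$, we see that the measures of the sets of active times add up to at most $Q$. At most $Qm$ of these $2Qm$ measures can exceed $1/m$.
\qed

\medskip

Let us set
\begin{equation}\label{def.lambda}
 \lambda=\lambda(m)=\frac{5\log m+3Q}{m}.
\end{equation}

\begin{lem}\label{lem.count}
Every set $A\subset G_R$ of $d$-diameter at most $R$ is covered by at most $e^{\lambda R}$ balls of radius $4$ for the pseudo-distance $d_{1/4}$.
\end{lem}

\textbf{Proof} Assume $A\neq\emptyset$, and put $t_i=\frac14+\frac{i}{4R}$ for $0\leq i\leq3R$. By (D2), the distance between two points of $A$ changes by at most $1$ from time $t_i$ to time $t_{i+1}$. Choose a maximal $d_{t_i}$-separated subset $A_i$ of $A$. The set $A_{3R}$ consists of a single point $y_0$.

\smallskip

\textbf{Step 1} We encode a point $y\in A$ by following it backwards in time.

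Start with $i_0=3R$ and $y_0$. Suppose that $i_l$ and $y_l\in A$ have been chosen, with $d_{t_{i_l}}(y,y_l)\leq1$. If $d_{1/4}(y,y_l)\leq4$, we stop. Otherwise let $i_{l+1}<i_l$ be the largest index $i$ such that $d_{t_i}(y,y_l)>4$. This distance is at most $5$. Choose $y_{l+1}\in A_{i_{l+1}}$ with $d_{t_{i_{l+1}}}(y,y_{l+1})\leq1$.

The process stops after some number $\ell$ of steps, and then $d_{1/4}(y,y_\ell)\leq4$. The point $y_{l+1}$ is within $d_{t_{i_{l+1}}}$-distance $6$ of $y_l$. By (D3), there are at most $Q$ possibilities for it once $y_l$ and $i_{l+1}$ are known.

\smallskip

\textbf{Step 2} We have $\ell\leq5R/m$.

The $\ell$ intervals $I_l=[t_{i_{l+1}},t_{i_l}]$ have disjoint interiors, so at most $R/m$ of them are longer than $m/R$. Let $I_l$ be one of the others. On $I_l$ the function $d_t(y,y_l)$ decreases from a value $>4$ to a value $\leq1$. By (D2), the times at which it lies in $[3,4]$ form a subinterval of length at least $1/(4R)$. All these times are $R$-active for $y$, with witness $y_l$. Since $y\in G_R$, there are at most $4R/m$ such intervals.

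\smallskip

\textbf{Step 3} The indices $i_1>\dots>i_\ell$ form a subset of $\{0,\dots,3R-1\}$. The number of possible end points $y_\ell$ is thus at most
$$ \sum_{\ell\leq5R/m}\binom{3R}{\ell}Q^\ell\ \leq\ m^{5R/m}\Big(1+\frac Qm\Big)^{3R}\ \leq\ e^{\lambda R}.$$
The balls of radius $4$ around these points cover $A$.
\qed

\section{Property A}

For finitely supported probability measures $\mu,\mu'$, we denote by
$$h(\mu,\mu')=\|\sqrt\mu-\sqrt{\mu'}\|_{\ell^2}$$
the Hellinger distance. We have $h^2=2-2\sum\sqrt{\mu\mu'}$. By the Cauchy--Schwarz inequality, $\|\mu-\mu'\|_{\ell^1}\leq2h(\mu,\mu')$, and $h$ does not increase under push-forward.

\subsection{Halving the distance to the base point.}

\begin{prop}\label{prop.half}
Let $m\geq2$ and $r\geq4(8m)^{2Qm}$, and let $F$ be a finite subset of $B(o,r)$. There are finitely supported probability measures $(K_x)_{x\in F}$ on $X$ such that $K_x$ is supported in $B(x,r/2)$ and
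$$ h(K_x,K_{x'})\leq34\,\lambda(m)\,d(x,x').$$
\end{prop}

\textbf{Proof} Let $E$ be a maximal $d_{1/4}$-separated subset of $F$. Choose a map $\pi:F\to E$ with $d_{1/4}(y,\pi(y))\leq1$. For a scale $R$, and for $x\in F$ and $w\in E$, put
$$ \rho(x,w)=\dist\big(x,\,G_R\cap\pi^{-1}(w)\big),\qquad
 f_x(w)=\max\big(e^{-2\lambda\rho(x,w)}-e^{-\lambda R},\,0\big).$$
Here $\dist$ refers to the original distance $d$, and it is infinite if the set is empty. All norms in this proof are $\ell^2$ norms.

The support of $f_x$ is contained in $\pi(G_R\cap B(x,R/2))$. By Lemma \ref{lem.count} and (D3), it has at most $Qe^{\lambda R}$ elements. Since $\rho(\cdot,w)$ is $1$-Lipschitz, we have
$$ |f_x-f_{x'}|\leq2\lambda\,d(x,x')\,\big(f_x+f_{x'}+e^{-\lambda R}\big)$$
on the union of the two supports. Now $\lambda R\geq3Q$. The constant $e^{-\lambda R}$, restricted to this union, therefore has norm at most $\sqrt{2Q}\,e^{-\lambda R/2}\leq\frac12$. With $a_x=\max(\|f_x\|,\frac12)$, we obtain
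$$ \|f_x-f_{x'}\|\leq6\lambda\,d(x,x')\max(a_x,a_{x'}).$$

Put $g_{x,R}=f_x/a_x$. As $|a_x-a_{x'}|\leq\|f_x-f_{x'}\|$, we have
$$ \|g_{x,R}-g_{x',R}\|\leq\frac{2\,\|f_x-f_{x'}\|}{\max(a_x,a_{x'})}\leq12\lambda\,d(x,x').$$
If $x\in G_R$, then $f_x(\pi(x))=1-e^{-\lambda R}\geq\frac12$, so that $\|g_{x,R}\|=1$.

Consider now the function $g_x(w,R)=g_{x,R}(w)$ of both variables. By Lemma \ref{lem.scales},
$$ \|g_x\|\geq\sqrt{Qm},\qquad \|g_x-g_{x'}\|\leq12\lambda\sqrt{2Qm}\;d(x,x').$$
The unit vectors $g_x/\|g_x\|$ thus depend on $x$ with Lipschitz constant at most $24\sqrt2\,\lambda\leq34\lambda$. Let $K_x$ be the image of the probability measure $g_x^2/\|g_x\|^2$ under the map $(w,R)\mapsto\gamma_w(\frac14)$. It satisfies the required estimate.

Finally, if $g_x(w,R)\neq0$, then $w=\pi(y)$ for some $y\in F$ with $d(x,y)\leq R/2\leq r/8$. Hence $d(x,\gamma_w(\frac14))\leq r/8+r/4+1\leq r/2$.
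\qed

\subsection{Iteration.}

\begin{thm}\label{th.finiteA}
For every $\varepsilon>0$ there is $S=S(Q,\varepsilon)$ with the following property. For every finite set $F\subset X$ there are finitely supported probability measures $(\mu_x)_{x\in F}$ on $X$ such that $\mu_x$ is supported in $B(x,S)$ and
$$ \|\mu_x-\mu_{x'}\|_{\ell^1}\leq\varepsilon\,d(x,x').$$
\end{thm}

\textbf{Proof} For $j$ large in terms of $Q$, Proposition \ref{prop.half} applies with $r=2^j$ and $m=\lfloor j^{3/4}\rfloor$. The corresponding constants $\beta_j=34\lambda(m)$ are $O(j^{-3/4}\log j)$. We can therefore choose $j_0=j_0(Q,\varepsilon)$ so that the proposition applies for all $j>j_0$, and
$$ \sum_{j>j_0}\beta_j^2\leq\varepsilon^2/4.$$
For $o\in X$ and $j>j_0$, let $K^{o,j}_x$ be the measures it provides for the set $F\cap B(o,2^j)$.

Choose $J>j_0$ and a point $o_J$ with $F\subset B(o_J,2^J)$. Define by descending induction
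$$ \mu^J_x=\delta_{o_J},\qquad \mu_x^{j-1}=\sum_o\mu_x^j(o)\,K_x^{o,j}.$$
This makes sense, because $\mu^j_x$ is supported in $B(x,2^j)$ at each stage.

The measure $\mu^{j-1}_x$ is a marginal of the measure $\mu^j_x(o)K_x^{o,j}(o')$ on pairs $(o,o')$. Computing the Hellinger distance between these joint measures, we find
\begin{eqnarray*}
 h(\mu_x^{j-1},\mu_{x'}^{j-1})^2
 &\leq& h(\mu_x^{j},\mu_{x'}^{j})^2+\sum_o\sqrt{\mu^j_x(o)\mu^j_{x'}(o)}\;h(K_x^{o,j},K_{x'}^{o,j})^2\\
 &\leq& h(\mu_x^{j},\mu_{x'}^{j})^2+\beta_j^2\,d(x,x')^2 .
\end{eqnarray*}
The sum runs over the points $o$ lying in both supports, and for these both kernels are defined. It follows that $h(\mu_x^{j_0},\mu_{x'}^{j_0})\leq\frac\varepsilon2\,d(x,x')$. We take $\mu_x=\mu_x^{j_0}$ and $S=2^{j_0}$.
\qed

\medskip

\textbf{Proof of Theorem \ref{th.A}.} Exhaust a net $Z$ by finite sets $F$. Push the measures of Theorem \ref{th.finiteA} to $Z$ by a nearest point map. For each $x$ they are then supported in the fixed finite set $Z\cap B(x,S+1)$. A diagonal subsequence converges for all $x\in Z$, and the limit satisfies the same Lipschitz estimate.
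\qed

\medskip

\textbf{Proof of Corollary \ref{cor.exact}.} A CAT(0) group acts properly and cocompactly on a proper CAT(0) space. A Helly group acts in the same way on a proper injective metric space \cite{Helly}, and such a space has a convex geodesic bicombing \cite[Theorem 1.1]{DL}. In both cases the group is quasi-isometric to a space covered by Theorem \ref{th.A}. Property A implies coarse embeddability by \cite{Yu}, and exactness by \cite{HR,Ozawa}.
\qed

\subsection{Random partitions.}

\begin{cor}\label{cor.part}
For every $\varepsilon>0$ there is $S=S(Q,\varepsilon)$ such that every finite set $F\subset X$ has a random partition into pieces of diameter at most $S$, in which two points $x,x'$ lie in different pieces with probability at most $\varepsilon\,d(x,x')$.
\end{cor}

\textbf{Proof} We use the correlated sampling of \cite{KT}. Let $\mu_x$ be as in Theorem \ref{th.finiteA}, and let $\Omega$ be the union of their supports. Take independent uniform points $(w_i,u_i)$ of $\Omega\times[0,1]$. Assign to $x$ the first $w_i$ for which $u_i<\mu_x(w_i)$. The points $x$ and $x'$ receive different values with probability at most
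$$\frac{\sum|\mu_x-\mu_{x'}|}{\sum\max(\mu_x,\mu_{x'})}\leq\varepsilon\,d(x,x').$$
The fibres of this assignment are the pieces. Their diameter is at most twice the constant of Theorem \ref{th.finiteA}.
\qed

\section{Chains and fillings}

From now on $X$ is a complete CAT(0) space. A \emph{$j$-simplex} is an ordered tuple $\sigma=(x_0,\dots,x_j)$ of points, and repetitions are allowed. For $F\subset X$, we denote by $C^a_j(F)$ the free abelian group on the $j$-simplices in $F$ of diameter at most $a$, with the usual boundary operator. Its elements are the chains of \emph{mesh} at most $a$. The norm $|c|$ of a chain is the sum of the absolute values of its coefficients. A $0$-chain is called a cycle if its coefficients add up to zero.

For two maps $u,v$ defined on the vertices, the \emph{prism}
$$ P(x_0,\dots,x_j)=\sum_{i=0}^j(-1)^i\,(ux_0,\dots,ux_i,vx_i,\dots,vx_j)$$
satisfies $\partial P+P\partial=v_\#-u_\#$.

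\begin{lem}\label{lem.cone}
Let $D\geq1$ be an integer, and let $z$ be a $j$-cycle of mesh at most $b$ supported in $B(o,D)$. Then $z=\partial w$, where $w$ is supported in the same ball, has mesh at most $b+1$, and satisfies $|w|\leq((j+1)D+1)\,|z|$.
\end{lem}

\textbf{Proof} The maps $u_i(x)=\gamma_{ox}(i/D)$, $0\leq i\leq D$, are $1$-Lipschitz. On the ball, two consecutive ones differ by at most $1$. Add the $D$ prisms between them, applied to $z$, to the cone with vertex $o$ over the cycle $u_{0\#}z$.
\qed

\begin{defn}
Let $\phi:F\to X$ be $1$-Lipschitz. A chain map $U$ is \emph{$D$-close} to $\phi$ if it sends vertices to vertices and if, for each simplex $\sigma=(x_0,\dots,x_j)$ of its domain, $|U\sigma|\leq D$ and $U\sigma$ is supported in $B(\phi(x_0),D)$.
\end{defn}

\begin{lem}\label{lem.ext}
Given $a,k,D$, there is $D'=D'(a,k,D)\geq D$ such that the following holds.
\begin{enumerate}[A)]
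\item Consider a partition of $F$, and a chain map $U$ defined on those simplices of $C^a_{\leq k}(F)$ which lie in a single piece. Assume that $U$ takes values in $C^b(X)$ and is $D$-close to $\phi$. Then $U$ extends to a chain map $C^a_{\leq k}(F)\to C^{b+k}(X)$ which is $D'$-close to $\phi$.
\item Let $T:C^a_{\leq k}(F)\to C^a(X)$ be a chain map which is $D$-close to the inclusion. Then $1-T=\partial H+H\partial$ in degrees $\leq k$, where $H\sigma$ has mesh at most $a+k+1$, has norm at most $D'$, and is supported in $B(x_0,D')$.
\end{enumerate}
\end{lem}

\textbf{Proof} We proceed by induction on the dimension of $\sigma$. In (A), if $U\sigma$ is not yet defined, let it be the filling of the cycle $U\partial\sigma$ given by Lemma \ref{lem.cone}, with centre $\phi(x_0)$. In (B), let $H\sigma$ be the filling of the cycle $\sigma-T\sigma-H\partial\sigma$, with centre $x_0$. At each step the mesh grows by at most $1$. The norm and the radius are bounded in terms of $a$, $k$ and the bounds of the previous step.
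\qed

\section{Almost splitting}

Fix $o\in X$. For $t\geq0$, let $\phi_t(x)$ be the point reached from $x$ after travelling towards $o$ at unit speed for a time $t$, with a stop at $o$.

It is convenient to glue a half-line to $X$ at $o$. We get a CAT(0) space $X^+$, with a $1$-Lipschitz retraction $r:X^+\to X$. Let $c_x$ be the unit speed ray which starts at $x$ and ends in the half-line, so that $\phi_t(x)=r(c_x(t))$. The function $t\mapsto d(c_x(t),c_{x'}(t))$ is convex and bounded, hence non increasing. In particular, $\phi_t$ is $1$-Lipschitz.

\medskip

After a long time, the image of a bounded set lies close to a product.

\begin{lem}\label{lem.split}
Given $N,L,S,\Lambda$ and $\nu\geq1$, there is $t>0$ with the following property. Let $X\in\HH(N,\nu,L)$ and $o\in X$, and let $A\subset X$ be a non empty set of diameter at most $S$. Then there are a space $Y\in\HH(N,\nu-1,L)$, a map $f:A\to\R\times Y$, and a map $g$ from the closed $\Lambda$-neighbourhood of $f(A)$ to $X$, such that
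$$ d(fx,fx')\leq d(x,x')+5,\qquad d(gu,gu')\leq d(u,u')+3,\qquad d(gfx,\phi_tx)\leq2.$$
\end{lem}

\textbf{Proof} Suppose not. For each integer $t=i$, choose a counterexample $(X_i,o_i,A_i)$ and a point $x_i\in A_i$. Let $X_\infty$ be an ultralimit of the spaces $X_i^+$ with base points $c_{x_i}(i)$, and denote its base point by $*$. Limits are taken along the ultrafilter.

Every sequence $x_i'\in A_i$ defines a complete geodesic $s\mapsto\lim c_{x_i'}(i+s)$ of $X_\infty$. It stays within distance $S$ of the geodesic $c$ defined by $(x_i)$, so it is parallel to $c$. The union $P$ of all geodesics parallel to $c$ is isometric to $\R\times Y$, where $Y$ is a complete CAT(0) space \cite[II.2.14]{BH}.

If $d(x_i,o_i)-i\to+\infty$, then $X_\infty$ is an ultralimit of the spaces $X_i$. In this case $Y\in\HH(N,\nu-1,L)$ by properties (a) and (b) of section \ref{sec.def}. Otherwise $c$ eventually runs in the limit of the glued half-lines. Every parallel geodesic then meets $c$, so $Y$ is a point and again belongs to this class.

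Let $B$ be the ball of radius $S+\Lambda+1$ around $*$ in $P$, and let $E$ be a net of $B$. It is finite. Represent each $e\in E$ by a sequence $e_i\in X_i^+$. For almost all $i$ we have:
\begin{enumerate}[i)]
\item $|d(e_i,e_i')-d(e,e')|\leq1$ for all $e,e'\in E$;
\item for every $x\in A_i$ there is $e\in E\cap B(*,S+1)$ with $d(c_x(i),e_i)\leq2$.
\end{enumerate}
To see (ii), note that a sequence of points violating it would define a point of $P\cap B(*,S)$ at distance at least $2$ from $E\cap B(*,S+1)$, which is impossible.

Fix such an $i$. Let $f(x)$ be a point $e$ given by (ii). For $u\in B$ put $g(u)=r(e_i)$, where $e$ is a point of $E$ nearest to $u$. The three inequalities follow from (i) and (ii). This contradicts the choice of $(X_i,o_i,A_i)$.
\qed

\section{Contraction of chains above the rank}

The next theorem is the common source of Theorems \ref{th.sob} and \ref{th.iso}. It is important that the mesh of the image depends neither on $a$ nor on $\eta$. All random objects in it take finitely many values.

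\begin{thm}\label{th.contr}
Given $N,L,\nu,k,a$ and $\eta>0$, there is $D<\infty$ with the following property. For every $X\in\HH(N,\nu,L)$ and every finite set $F\subset X$, there is a random chain map
$$ T:C^a_{\leq k}(F)\to C^{\,\nu(k+4)}(X)$$
which is always $D$-close to the inclusion and satisfies
$$ \E\,|T\sigma|\leq\eta\qquad\text{for every simplex $\sigma$ with }\ \nu<\dim\sigma\leq k.$$
\end{thm}

\textbf{Proof} We argue by induction on $\nu$. If $\nu=0$, the diameter of $X$ is at most $L$. We then send all vertices to one point and all other simplices to $0$. Assume now that $\nu\geq1$.

\smallskip

\textbf{Step 1} Choice of the constants.

Put $a_1=a+5$ and $\kappa=1+k(a_1+1)$. Let $D_1$ be the constant given by the induction hypothesis for the data $N,L,\nu-1,k,a_1$ and $\eta/(2\kappa)$. Put
$$ \Lambda=D_1+2a_1+1,\qquad D_2=\max(\kappa D_1,\Lambda+5),\qquad D_3=D'(a,k,D_2),$$
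with $D'$ as in Lemma \ref{lem.ext}.

By Corollary \ref{cor.part}, there is a number $S$, independent of $X$ and $F$, and a random partition of $F$ into pieces of diameter at most $S$, such that each simplex of $C^a_{\leq k}(F)$ meets several pieces with probability at most $\eta/(2D_3)$.

Finally, let $t$ be given by Lemma \ref{lem.split} for these values of $S$ and $\Lambda$. Fix any point $o\in X$ and write $\phi=\phi_t$. Observe that $D_3$ was chosen before $S$ and $t$.

\smallskip

\textbf{Step 2} The chain map on one piece.

Let $A$ be a piece, and let $Y$, $f=(f_1,f_2)$ and $g$ be as in Lemma \ref{lem.split}. The induction hypothesis provides a random chain map $T_Y$ on $C^{a_1}_{\leq k}(f_2(A))$.

For an integer $s$ and a chain $c$ in $Y$, let $s\times c$ be the copy of $c$ in $\{s\}\times Y$. Let $[s,s+1]\times c$ be the prism from $s\times c$ to $(s+1)\times c$. We extend this to all integer intervals by the rule $[s,s']+[s',s'']=[s,s'']$. Then
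$$ \partial\big([s,s']\times c\big)=s'\times c-s\times c-[s,s']\times\partial c.$$
For a simplex $\sigma=(x_0,\dots,x_j)$ of $C^a_{\leq k}(A)$, put $s_i=\lfloor f_1(x_i)\rfloor$ and $y_i=f_2(x_i)$, and define
\begin{equation}\label{def.U}
 U\sigma=g_\#\Big(s_0\times T_Y(y_0,\dots,y_j)+[s_0,s_1]\times T_Y(y_1,\dots,y_j)\Big).
\end{equation}
The second term is omitted if $j=0$. This is the Alexander--Whitney formula for a product with a line. The two rules above show that $\partial U=U\partial$.

The chain in parentheses is supported within distance $\Lambda$ of $f(x_0)$. Hence $U\sigma$ is defined, and it is supported in $B(\phi(x_0),\Lambda+5)$. Its mesh is at most $(\nu-1)(k+4)+4$. Since $|s_1-s_0|\leq a_1+1$, we have
$$ |U\sigma|\leq|T_Y(y_0,\dots,y_j)|+k(a_1+1)\,|T_Y(y_1,\dots,y_j)|.$$
Thus $U$ is $D_2$-close to $\phi$. If $j>\nu$, both simplices on the right have dimension larger than $\nu-1$. In that case $\E|U\sigma|\leq\eta/2$, conditionally on the partition.

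\smallskip

\textbf{Step 3} Gluing the pieces.

Carry out Step 2 on every piece. By Lemma \ref{lem.ext} (A), the resulting map extends to a chain map $T$ on $C^a_{\leq k}(F)$ which has mesh at most $\nu(k+4)$ and is $D_3$-close to $\phi$. It is therefore $(D_3+t)$-close to the inclusion. For $\nu<\dim\sigma\leq k$ we obtain
$$ \E|T\sigma|\leq\frac\eta2+D_3\cdot\frac{\eta}{2D_3}=\eta .$$
\qed

\section{The linear isoperimetric inequality}

\begin{prop}\label{prop.iso}
Let $X\in\HH(N,\nu,L)$, $k\geq\nu$ and $a\geq\nu(k+5)$. Every cycle $z\in C^a_k(X)$ bounds a chain $w$ of mesh at most $a+k+1$ such that $|w|\leq C|z|$. The constant $C$ depends only on $N,L,\nu,k,a$.
\end{prop}

\textbf{Proof} Fillings of mesh at most $a+k+1$ exist by Lemma \ref{lem.cone}. Let $w$ be one of least norm, and let $F$ be its set of vertices. Apply Theorem \ref{th.contr} to $C^{a+k+1}_{\leq k+1}(F)$, with $\eta=\frac12$. Since $k+1>\nu$, some value $T$ of the random map satisfies $|Tw|\leq\frac12|w|$.

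The map $T$ takes values in $C^a(X)$. Let $H$ be given by Lemma \ref{lem.ext} (B) for its restriction to $C^a_{\leq k}(F)$. Then $z=\partial(Tw+Hz)$, and this filling has mesh at most $a+k+1$. By minimality, $|w|\leq\frac12|w|+D'|z|$.
\qed

\medskip

\textbf{Proof of Theorem \ref{th.iso}.} We have $X\in\HH(N,\nu,L)$ for $\nu=\rk X$ and some $L$. It remains to pass from currents to chains and back. The constants $C$ below do not depend on $z$.

To a simplex $(x_0,\dots,x_j)$ we associate a straight singular simplex, defined inductively as the geodesic cone with vertex $x_0$ over the straight simplex of $(x_1,\dots,x_j)$. By convexity it is Lipschitz, with a constant bounded in terms of $j$ and of the diameter. The construction commutes with taking faces. It defines a chain map $\mathrm{st}$ into integral currents, with $\Mass(\mathrm{st}\,c)\leq C(j,a)|c|$ on $C^a_j(X)$.

Let $Z$ be a net, with a total order. Let $K$ be the simplicial complex formed by the subsets of $Z$ of diameter at most $4$, with regular Euclidean simplices of side $1$. It is locally finite and finite dimensional. The functions $\max(2-d(\cdot,x),0)$, $x\in Z$, divided by their sum, are the barycentric coordinates of a Lipschitz map $\pi:X\to K$. The straight simplices define a Lipschitz map $s:K\to X$, and $s\pi$ is at bounded distance from the identity. The geodesic homotopy between these two maps is Lipschitz, so
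$$ z=s_\#\pi_\#z+\partial V_1,\qquad \Mass(V_1)\leq C\,\Mass(z).$$

We now apply the Federer--Fleming deformation theorem in $K$ (see the appendix of \cite{BWY} for this setting). It gives a simplicial integral cycle $P$ and an integral current $V_2$ such that
$$ \pi_\#z=P+\partial V_2,\qquad |P|+\Mass(V_2)\leq C\,\Mass(z).$$
Listing vertices in increasing order, we regard $P$ as a cycle of $C^4_k(X)$, so that $s_\#P=\mathrm{st}\,P$. Let $w$ be its filling given by Proposition \ref{prop.iso}. Then $V=V_1+s_\#V_2+\mathrm{st}\,w$ has boundary $z$ and mass at most $C\,\Mass(z)$.
\qed

\section{$L_{q,p}$-cohomology and the Sobolev inequality}

As in \cite{GT}, the exterior differential is understood in the sense of currents, and $H^k_{q,p}(M)$ is the space of closed $k$-forms in $L^p$ modulo those which have a primitive in $L^q$.

\begin{thm}\label{th.sobgen}
Let $M$ be a Cartan--Hadamard manifold of dimension $n$ whose sectional curvature is bounded below, and let $\nu=\rk M$. There is $p_0\in(n,\infty)$ such that the inequality (\ref{ineq.sob}) holds, and hence $H^k_{q,p}(M)=0$, whenever $k>\nu$ and $p_0\leq p\leq q\leq\infty$.
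\end{thm}

Only finitely many degrees are involved, so we may fix $k>\nu$. Let $Z$ be a net of $M$, and put
$$ a=\nu(k+5)+4,\qquad a'=a+k+3.$$
In this section chains have real coefficients. A cochain is a function on simplices, and $\delta$ denotes the coboundary.

\subsection{The discrete problem.}

\begin{prop}\label{prop.lp}
There are $p_0\in(n,\infty)$ and $C$ such that the following holds for $p_0\leq p\leq\infty$. If $c\in\ell^p$ is a cocycle on $C^{a'}_k(Z)$, then there is a cochain $b$ on $C^a_{k-1}(Z)$ such that $\delta b=c$ on $C^a_k(Z)$ and $\|b\|_{\ell^p}\leq C\|c\|_{\ell^p}$.
\end{prop}

\textbf{Proof} For a finite set $F\subset Z$, take the random map of Theorem \ref{th.contr} on $C^{a'}_{\leq k+1}(F)$, with $\eta=\frac12$. Take also the homotopy of Lemma \ref{lem.ext} (B) for its restriction to $C^a_{\leq k}(F)$. Move all vertices to nearest points of $Z$, which increases the mesh by at most $2$, and take expectations. The image of a given simplex then stays in a bounded subset of a finite dimensional space as $F$ exhausts $Z$. A diagonal limit yields a chain map and a homotopy
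$$ T:C^{a'}_{\leq k+1}(Z)\to C^a(Z),\qquad H:C^a_j(Z)\to C^{a'}_{j+1}(Z)\quad(j\leq k),$$
with $1-T=\partial H+H\partial$ on $C^a_{\leq k}(Z)$. Both send a simplex to a chain of bounded norm supported at bounded distance from it. Moreover $|T\sigma|\leq\frac12$ for every $k$-simplex $\sigma$.

By bounded geometry, the transposed operators $T^*$ and $H^*$ are bounded on $\ell^1$ and on $\ell^\infty$. On $k$-cochains, $T^*$ has norm at most $\frac12$ on $\ell^\infty$. By interpolation it has norm at most $\frac34$ on $\ell^p$ for all $p\geq p_0$, if $p_0$ is large.

The cochains $c_i=(T^*)^ic$ are cocycles on $C_k^{a'}(Z)$, and $c_i-c_{i+1}=\delta H^*c_i$ on $C^a_k(Z)$. We take $b=\sum_{i\geq0}H^*c_i$.
\qed

\subsection{Proof of Theorem \ref{th.sobgen}.}

We use Weil's double complex. By the Rauch comparison theorem, the balls of a given radius in $M$ are uniformly bi-Lipschitz diffeomorphic to a Euclidean ball. On such a ball, a closed form of positive degree in $L^p$ has a primitive in $L^q$, with a uniform bound, as soon as $\frac1p-\frac1q<\frac1n$. This is the Poincar\'e Lemma of \cite{IL}, see \cite[\S 11]{GT}. It applies to our pair $(p,q)$, because $p>n$, and also to the pair $(q,q)$.

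\smallskip

Let $\omega\in L^p$ be a closed $k$-form, and put $R_j=(k+1-j)a'+3$. For $0\leq j\leq k-1$ and each $j$-simplex $\sigma=(x_0,\dots,x_j)$ of $C^{a'}(Z)$, we choose a $(k-1-j)$-form $\alpha^j_\sigma$ on $B(x_0,R_j)$ such that
$$ d\alpha^0_{x_0}=\omega,\qquad d\alpha^j_\sigma=(-1)^{j+1}(\delta\alpha^{j-1})_\sigma\quad(j\geq1).$$
This can be done by induction on $j$, since the right hand side is defined and closed on that ball. The Poincar\'e Lemma gives
$$ \|\alpha^j_\sigma\|_{L^q}\leq C\,\|\omega\|_{L^p(B(x_0,\,2R_0))}.$$
The functions $(\delta\alpha^{k-1})_\sigma$ are closed on $B(x_0,R_k)$, hence constant. They form a cocycle $c$ on $C_k^{a'}(Z)$, and $\|c\|_{\ell^p}\leq C\|\omega\|_{L^p}$ by bounded geometry. Let $b$ be given by Proposition \ref{prop.lp}.

\smallskip

Let $(\psi_x)_{x\in Z}$ be a smooth partition of unity with uniformly bounded gradients, such that $\psi_x$ is supported in $B(x,2)$. For a family $\alpha$ of forms indexed by $j$-simplices, put
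$$ W\alpha=\sum_{\sigma=(x_0,\dots,x_j)}\psi_{x_0}\,d\psi_{x_1}\wedge\dots\wedge d\psi_{x_j}\wedge\alpha_\sigma .$$
Only simplices of diameter at most $4\leq a$ contribute. From $\sum\psi_x=1$ and $\sum d\psi_x=0$ we get
$$ d\,W\alpha=W(\delta\alpha)+(-1)^jW(d\alpha).$$
It follows that
$$ dW\alpha^0=W\delta\alpha^0+\omega,\qquad dW\alpha^j=W\delta\alpha^j-W\delta\alpha^{j-1}\quad(j\geq1),\qquad dWb=Wc.$$
The form
$$ \theta=\sum_{j=0}^{k-1}W\alpha^j-Wb$$
therefore satisfies $d\theta=\omega$. The sums defining $W$ have bounded overlap, and $\|\cdot\|_{\ell^q}\leq\|\cdot\|_{\ell^p}$ because $q\geq p$. Hence $\|\theta\|_{L^q}\leq C\|\omega\|_{L^p}$.
\qed

\subsection{Proof of Theorem \ref{th.sob}.}

In the cocompact case, $\rk M$ is the largest dimension of a flat. The first assertion is thus a special case of Theorem \ref{th.sobgen}. It remains to show that $H^k_{\infty,\infty}(M)\neq0$ for $1\leq k\leq\nu$.

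Choose a $k$-flat in $M$ and an orthonormal frame of its normal bundle. The normal exponential map identifies $M$ with $\R^k\times\R^{n-k}$. The first projection is the nearest point projection onto the flat, so it is $1$-Lipschitz. The pull-back $\omega$ of the volume form of $\R^k$ is therefore closed and bounded. Suppose that $\omega=d\theta$ with $\theta\in L^\infty$.

Let $\chi$ be a smooth cut-off function on $\R^k$ with $\int\chi\geq R^k$ and $\int|d\chi|\leq CR^{k-1}$. Over the support of $\chi$, our identification is $2$-bi-Lipschitz on a thin enough tube around the flat. Let $\beta$ be a non negative form of top degree on $\R^{n-k}$, of integral $1$, whose support is so small that $\chi\beta$ is supported in this tube. Then
$$ R^k\leq\Big|\int_M\omega\wedge\chi\beta\Big|=\Big|\int_M\theta\wedge d\chi\wedge\beta\Big|\leq C\,\|\theta\|_{L^\infty}R^{k-1}.$$
This is false for large $R$.
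\qed

\subsection{Exponents close to $1$.}

\begin{cor}
With $M$, $\nu$ and $p_0$ as in Theorem \ref{th.sobgen}, we have $H^k_{p,p}(M)=0$ for $1\leq k<n-\nu$ and $1<p\leq p_0/(p_0-1)$.
\end{cor}

\textbf{Proof} Since $M$ is complete, the adjoint of $d$ on $L^p$ is $\pm d$ on $L^{p'}$, where $p'=p/(p-1)\geq p_0$. By Theorem \ref{th.sobgen}, the $L^{p'}$ complex is exact in the degrees $n-k$ and $n-k+1$. By the closed range theorem, exactness in degree $n-k+1$ implies that $d(L^p)\cap L^p$ is, in degree $k$, the annihilator of the closed $(n-k)$-forms in $L^{p'}$. These forms have primitives in $L^{p'}$, so every closed $k$-form in $L^p$ annihilates them.
\qed

\end{document}
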